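\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tW}{\widetilde W}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\vol}{vol}

\title{Connectedness of ordinary Igusa towers on arbitrary Shimura varieties}
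\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Igusa proved that the tower of trivialisations of the \'etale $p$-divisible group over the ordinary locus of a modular curve is connected. We prove the corresponding statement for every Shimura variety, including those of exceptional type, and for every prime at which there is a $\mu$-ordinary locus: the fibre of the Hodge--Tate period map over a $\mu$-ordinary point meets each connected component of the compactified infinite-level Shimura variety in a connected set. No integral model is used. Along the way, we show that the zero locus of an analytic function on a profinite \'etale Galois tower cannot disconnect the tower if it meets each Galois orbit in a set of measure zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $(G,\mathfrak X)$ be a Shimura datum, $p$ a prime number, and $K^p\subseteq G(\mathbb A_f^p)$ a neat compact open subgroup. Fix an embedding of the reflex field into $C=\mathbb C_p$. For a compact open subgroup $U\subseteq G(\bQ_p)$, let $X_U$ be the Berkovich space over $C$ attached to the Shimura variety of level $K^pU$. Fix one such subgroup $U_0$ and a smooth projective toroidal compactification of $X_{U_0}$ with normal crossings boundary. For $U\subseteq U_0$, let $X_U^\tor$ be its normalisation in $X_U$. We put
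\[
\tX=\varprojlim_U X_U\qquad\text{and}\qquad \tX^\tor=\varprojlim_U X_U^\tor .
\]
The $p$-adic Riemann--Hilbert correspondence of \cite{DLLZ} gives a \emph{Hodge--Tate period map}
\[
\pi^\tor\colon\tX^\tor\to\Fl^\an ,
\]
where $\Fl$ is the flag variety of $G_C$ attached to the Hodge cocharacter $\mu$; see \cite{BP,RC2}.

The fibres of this map are the analytic counterparts of Igusa varieties. For compact PEL Shimura varieties of type A or C at an unramified prime, Caraiani and Scholze showed that each fibre has the same \'etale cohomology as an Igusa variety in characteristic~$p$, and so has the same connected components \cite[\S4.4]{CS}. The fibres make sense for every Shimura datum, whether or not an integral model is available.

We call a point $z\in\Fl(\overline{\bQ}_p)$ \emph{ordinary} if the corresponding parabolic subgroup $Q_z$ contains a parabolic subgroup of $G$ defined over $\bQ_p$. When $G_{\bQ_p}$ is quasi-split such points exist, and they make up the $\mu$-ordinary Newton stratum of $\Fl$. The \emph{ordinary Igusa tower} at an ordinary point $z$ is the fibre
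\[
\Ig_z=(\pi^\tor)^{-1}(z).
\]
The problem we address is to find its connected components. The prototype is the following result, on which the $q$-expansion principle for $p$-adic modular forms rests.

\begin{thm*}[{\cite{Igusa}}]
Let $N\geq4$ be prime to $p$. The $\bZ_p^\times$-torsor of trivialisations of the \'etale part of the universal $p$-divisible group over the ordinary locus of $Y_1(N)_{\overline{\bF}_p}$ is connected.
\end{thm*}

Our main result extends this to all Shimura varieties, with no restriction on $p$ or on the ramification of $G$ at~$p$.

\begin{thm}\label{thm:main}
Let $(G,\mathfrak X)$ be any Shimura datum, $p$ any prime, and $z\in\Fl(\overline{\bQ}_p)$ an ordinary point. Then the intersection of $\Ig_z$ with each connected component of $\tX^\tor$ is non-empty and connected.
\end{thm}

This also determines the components of the ordinary locus at every finite level. Write $X_U^\ord\subseteq X_U^\tor$ for the image of the union of all the ordinary Igusa towers.

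\begin{cor}\label{cor:ordinary}
Suppose that there is an ordinary point, and let $P(\bQ_p)$ be its stabiliser in $G(\bQ_p)$. For every compact open $U\subseteq U_0$ there is a natural bijection
\[
\pi_0(X_U^\ord)\cong U\backslash\bigl(G(\bQ_p)/P(\bQ_p)\times\pi_0(\tX)\bigr).
\]
If $U$ is hyperspecial, then each component of $X_U^\tor$ contains exactly one component of $X_U^\ord$.
\end{cor}

\begin{rmk}
Igusa's theorem was extended to Hilbert modular varieties by Ribet \cite{Ribet}, to Siegel modular varieties by Faltings--Chai and Chai--Oort \cite{FC,CO}, and to PEL varieties of types A and C by Hida \cite{Hida1,Hida2}. The most general results we know of in the literature are those of Kret--Shin \cite{KS} and van Hoften--Xiao \cite{vHX}. Both concern data of Hodge type, the first when $G_{\bQ_p}$ is unramified, the second when $p>2$ and $G_{\bQ_p}$ is tamely ramified, under some further conditions. Their proofs use the special fibre of an integral model and the arithmetic of abelian varieties over finite fields. For exceptional Shimura varieties, the integral models of \cite{BST,MY} are only constructed for sufficiently large~$p$.

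The papers \cite{CO,KS,vHX} also treat other non-basic Newton strata, about which we prove nothing. Note too that for a non-compact Shimura variety Theorem~\ref{thm:main} concerns the fibre in $\tX^\tor$, which is the analogue of a partially compactified Igusa variety.
\end{rmk}

We now outline the proof. Write $\pi$ for the restriction of $\pi^\tor$ to $\tX$. There are two steps.
\begin{enumerate}
\item[(a)] For every non-empty Zariski open $\Omega\subseteq\Fl$, the set $\pi^{-1}(\Omega^\an)$ meets each component of $\tX$ in a connected set.
\item[(b)] At sufficiently small finite level, the image of $\Ig_z$ has finitely many components.
\end{enumerate}
An ordinary point $z$ is an attracting fixed point of some $t\in G(\bQ_p)$, and its basin of attraction is a Zariski open set $\Omega$. By (b), a locally constant function near the image of $\Ig_z$ is invariant under a power of $t$. It therefore spreads out to $\pi^{-1}(\Omega^\an)$, where (a) applies. The use of a contracting Hecke operator to pass between a small and a large part of the flag variety comes from Scholze \cite{Sch15} and Boxer--Pilloni \cite{BP}.

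For (b), we bound from below the monodromy of an open subset of $X_U$. Here the input is the geometric Sen morphism, computed by Pan for modular curves \cite{Pan} and by Rodr\'iguez Camargo in general \cite{RC2}. Step (a) follows from a theorem which has nothing to do with Shimura varieties.

\begin{thm}\label{thm:zeros}
Let $S$ be a smooth connected quasi-projective variety over $C$, and let $\widetilde S\to S^\an$ be the analytification of a connected profinite \'etale Galois cover with group $\Gamma$. Let $\omega$ be a line bundle on $S$ and $f\in H^0(\widetilde S,\omega\otimes\hO)$. Suppose that for every point $x\in\widetilde S$ the set $\{\gamma\in\Gamma: f(\gamma x)=0\}$ has Haar measure zero. Then the open subset $\{f\neq0\}$ of $\widetilde S$ is non-empty and connected.
\end{thm}

\begin{rmk}
When $\Gamma$ is finite, Theorem~\ref{thm:zeros} is a consequence of the Riemann extension theorem. At infinite level the zero locus can have non-empty interior: a Hodge--Tate coordinate on the modular tower vanishes on all of $\Ig_z$, whose image at each finite level contains an affinoid domain, and more generally the identity theorem fails for sections of $\hO$. So we do not try to extend functions across the zero locus, as is done for the boundary in \cite[\S II.3]{Sch15}. We show instead that almost every Galois translate of a path avoids it. The estimate behind this is a non-archimedean version of the length--area method of Beurling and Ahlfors \cite{Ahlfors}.
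\end{rmk}

\subsection{Notation}

Analytic spaces are Berkovich spaces over $C$; in particular they are locally connected. A tower of analytic spaces is given the inverse limit topology. We write $\hO$ for the completed structure sheaf on the pro-\'etale site of the associated adic space \cite{Sch13}, and we fix a generator of $\bZ_p(1)$ in order to ignore Tate twists. Haar measures on compact groups have total mass~$1$.

We let $G(\bQ_p)$ act on $\tX$ from the left, by inverting the usual right action. We write $d=\dim X_U$, $\fg=\operatorname{Lie}G^\ad_{\bQ_p}$, and $\fn_z$ for the Lie algebra of the unipotent radical of $Q_z$. Finally, $G^+$ denotes the image in $G(\bQ_p)$ of $G^{\mathrm{sc}}(\bQ_p)$, where $G^{\mathrm{sc}}$ is the simply connected cover of the derived group.

\section{Zero loci in profinite \'etale towers}\label{s:zeros}

In this section we prove Theorem~\ref{thm:zeros}. The main point is an estimate for finite covers of an annulus in which the constant does not depend on the cover.

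\subsection{An estimate on annuli}

Let $A$ be a closed strictly affinoid annulus with coordinate $T$. We identify its skeleton with a compact interval $J$ by means of $s=\log|T|$. We will use the following consequence of simultaneous semistable reduction \cite{ABBR,CTT}. If $A'\to A$ is finite \'etale, then after removing finitely many points from $J$, the preimage of the open annulus over each remaining interval is a disjoint union of open annuli.

In particular, consider a path running along finitely many edges of a skeleton of a smooth curve. Its continuous lifts to a given finite \'etale cover form a finite set, which is non-empty because such covers are open and closed maps. Passing to the inverse limit, the path lifts to any profinite \'etale cover.

\begin{lem}\label{lem:annulus}
Let $I$ be a compact interval of positive length in the interior of $J$, and let $s_0\in I$. There is a constant $\kappa$, depending only on $I$ and $J$, with the following property. Let $A'\to A$ be a torsor under a finite group $H$, let $c\colon I\to A'$ be a continuous lift of $I$, and let $g\in\cO(A')$ satisfy $|g|\leq1$. For $h\in H$ put
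\[
\psi_h(s)=-\log|g(h\,c(s))|\in[0,\infty].
\]
Then for all $n>0$ we have
\[
\#\bigl\{h\in H:\psi_h(s_0)\leq n,\ \max_I\psi_h\geq2n\bigr\}\leq\frac\kappa n\sum_{h\in H}\min(\psi_h(s_0),2n).
\]
\end{lem}

\begin{proof}
Write $\Sigma$ for the sum on the right-hand side.

We first recall a form of Jensen's inequality. There is a constant $\kappa_0$ such that every non-zero $F\in\cO(A)$ with $|F|\leq1$ has at most $-\kappa_0\log|F(s_0)|$ zeros with $\log|T|\in I$, counted with multiplicity. Indeed, $\phi=\log|F|$ is convex and non-positive on $J$, and the number of zeros is the total increase of its slope across $I$. If $\eta$ is the distance from $I$ to the ends of $J$, convexity gives $\phi\geq\phi(s_0)|J|/\eta$ on $J$. Hence the one-sided slopes of $\phi$ at points of $I$ have absolute value at most $-\phi(s_0)|J|/\eta^2$, and we may take $\kappa_0=2|J|/\eta^2$.

Let $a\in(n,2n)\cap\log|C^\times|$. The residue field of $C$ is infinite, so we may choose $b\in C$ with $|b|=e^{-a}$ such that $|g-b|=\max(|g|,|b|)$ at each of the finitely many points above $s_0$. The norm $F\in\cO(A)$ of $g-b$ satisfies $|F|\leq1$ and
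\[
-\log|F(s_0)|=\sum_{h\in H}\min(\psi_h(s_0),a)\leq\Sigma .
\]
So $g-b$ has at most $\kappa_0\Sigma$ zeros above the annulus $\log|T|\in I$.

We now count these zeros from below. Remove finitely many points from $J$ so that, above each remaining open interval $J'$, the space $A'$ is a disjoint union of open annuli on each of which $g$ is either zero or invertible. Suppose that $J'$ meets $I$. Let $B$ be one of the annuli above it on which $g$ is invertible, with coordinate $T'$, and let $\delta$ be its degree over the annulus below. On $B$, the functions $|g|$ and $|T|$ are constant multiples of $|T'|^m$ and $|T'|^{\pm\delta}$ respectively, for some $m\in\bZ$. The group $H$ permutes the annuli above $J'$ transitively, with stabilisers of order $\delta$. So there are exactly $\delta$ elements $h$ for which $h\,c(I\cap J')\subseteq B$, and for each of them $|\psi_h'|=|m|/\delta$ on $I\cap J'$. If $m\neq0$ and these $\psi_h$ take the value $a$ at $s\in I\cap J'$, then $g-b$ has $|m|$ zeros in $B$, all above $\log|T|=s$.

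Summing over $J'$ and $B$, we obtain
\begin{equation}\label{eq:crossings}
\sum_{h\in H}\ \sum_{\substack{s\in I\\ \psi_h(s)=a}}|\psi_h'(s)|\leq\kappa_0\Sigma
\end{equation}
for all but finitely many $a\in(n,2n)\cap\log|C^\times|$. The left-hand side is a step function of $a$, so \eqref{eq:crossings} holds for all but finitely many real $a\in(n,2n)$. Integrating over $a$ gives
\begin{equation}\label{eq:energy}
\sum_{h\in H}\int_{\{s\in I\,:\,n<\psi_h(s)<2n\}}\psi_h'(s)^2\,ds\leq n\kappa_0\Sigma .
\end{equation}

Finally, suppose that $\psi_h(s_0)\leq n$ and $\max_I\psi_h\geq2n$. Then $g$ is not identically zero on the component of $A'$ containing $h\,c(I)$, so $\psi_h$ is finite, continuous and piecewise linear. The integral of $|\psi_h'|$ over $\{n<\psi_h<2n\}$ is therefore at least $n$. By the Cauchy--Schwarz inequality, $h$ contributes at least $n^2/|I|$ to \eqref{eq:energy}. The lemma follows with $\kappa=\kappa_0|I|$.
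\end{proof}

We now pass to infinite level, keeping $A$, $I$ and $s_0$ as above.

\begin{prop}\label{prop:avoid}
Let $\widetilde A\to A$ be a profinite \'etale torsor under a profinite group $\Gamma$, let $c\colon I\to\widetilde A$ be a continuous lift of $I$, and let $f\in\hO(\widetilde A)$. If $f(\gamma\,c(s_0))\neq0$ for almost all $\gamma\in\Gamma$, then for almost all $\gamma$ the function $f$ has no zero on $\gamma\,c(I)$.
\end{prop}

\begin{proof}
Take the fibre product of $\widetilde A$ with the tower of $p$-power roots of $T$, replace $\Gamma$ by $\Gamma\times\bZ_p$, and lift $c$ further. This changes neither the hypothesis nor the conclusion. Now $\widetilde A$ is affinoid perfectoid, so $f$ is a uniform limit of functions defined on finite Galois covers of $A$ \cite[Lemmas~4.6 and~4.10]{Sch13}. We may assume that $|f|\leq1$.

Put $\psi_\gamma(s)=-\log|f(\gamma\,c(s))|$, and let $Z\subseteq\Gamma$ be the closed set of those $\gamma$ for which $f$ has a zero on $\gamma\,c(I)$. Given $n>0$, choose a function $g$ on a finite Galois cover with $|f-g|<e^{-2n}$ everywhere. Replacing $f$ by $g$ does not alter $\min(\psi_\gamma,2n)$. So Lemma~\ref{lem:annulus} gives
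\[
\vol\{\gamma\in Z:\psi_\gamma(s_0)\leq n\}\leq\kappa\int_\Gamma\min\bigl(\psi_\gamma(s_0)/n,\,2\bigr)\,d\gamma .
\]
Let $n\to\infty$. Since $\psi_\gamma(s_0)$ is finite almost everywhere, the left-hand side tends to $\vol(Z)$. The right-hand side tends to $0$ by dominated convergence.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zeros}}

The set $\{f\neq0\}$ is non-empty by hypothesis. Suppose that it is the disjoint union of two non-empty open sets $O_1$ and $O_2$. Each $O_i$ contains the preimage of a non-empty open set at some finite level. Replacing $S$ by a finite level of the tower and $\Gamma$ by the corresponding open subgroup, we may assume that $O_i$ contains the preimage of a non-empty open set $V_i\subseteq S^\an$.

Choose a $C$-point in each $V_i$, and a morphism $D\to S$ from a smooth connected curve whose image contains both points. Then $D^\an$ has points $\xi_1,\xi_2$ of type~$2$ above $V_1,V_2$ respectively. Join them by a path in a skeleton of $D^\an$. This path is the union of finitely many points and the skeleta of finitely many open annuli. Lift it to a path $c$ in $D^\an\times_{S^\an}\widetilde S$.

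The skeleton of an open annulus is a countable union of compact intervals, each lying in the interior of the skeleton of a closed subannulus. The bundle $\omega$ is trivial on each closed annulus, so Proposition~\ref{prop:avoid} applies to each of these intervals. At the finitely many remaining points of the path we use the hypothesis of the theorem directly. We conclude that for almost all $\gamma\in\Gamma$ the section $f$ has no zero on $\gamma c$.

For any such $\gamma$, the image of $\gamma c$ in $\widetilde S$ is a path in $\{f\neq0\}$ which starts above $V_1$ and ends above $V_2$. It thus joins $O_1$ to $O_2$, a contradiction.\qed

\section{The Hodge--Tate period map}\label{s:HT}

We return to the Shimura datum $(G,\mathfrak X)$, and start by collecting the known results we need.

The map $\tX\to X_U$ is a profinite \'etale Galois cover, whose group is the quotient of $U$ by a closed central subgroup. For $U\subseteq U_0$, the topological space $X_U^\tor$ is the quotient of the compact Hausdorff space $\tX^\tor$ by $U$. By strong approximation,
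\begin{equation}\label{eq:strong}
\text{$G^+$ preserves each connected component of $\tX$;}
\end{equation}
see \cite[\S2.1]{Deligne}. Since $X_U^\tor$ is normal, removing the boundary from a connected open subset of $X_U^\tor$ leaves a connected dense subset, by the Riemann extension theorem \cite[\S3.3]{Ber}. In particular $\pi_0(\tX)=\pi_0(\tX^\tor)$.

Rodr\'iguez Camargo attaches to any pro-\'etale torsor under a $p$-adic Lie group a \emph{geometric Sen morphism}, from the tangent bundle of the base to the Lie algebra of the group tensored with $\hO$ \cite{RC1}. For our tower, after projecting to the adjoint group, this is a map of sheaves on $\tX$
\[
\theta\colon T_{X_U}\otimes\hO\to\fg\otimes_{\bQ_p}\hO .
\]

\begin{thm}[Diao--Lan--Liu--Zhu, Boxer--Pilloni, Rodr\'iguez Camargo]\label{thm:known}\leavevmode
\begin{enumerate}
\item The map $\pi^\tor$ is continuous and $U_0$-equivariant, and its restriction $\pi$ to $\tX$ is $G(\bQ_p)$-equivariant.
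\item The map $\theta$ is an isomorphism onto the subbundle of $\fg\otimes\hO$ whose fibre at $x$ is $\fn_{\pi(x)}$.
\item Let $W\subseteq X_U$ be a connected open set and $\tW$ a connected component of its preimage in $\tX$. Let $\Gamma\subseteq U$ be the stabiliser of $\tW$, and $\fh\subseteq\fg$ the Lie algebra of its image in $G^\ad(\bQ_p)$. Then on $\tW$ the map $\theta$ takes values in $\fh\otimes\hO$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), see \cite[\S4.4]{BP} and \cite{RC2}, where the period map is constructed from the results of \cite{DLLZ}. Part (2) is the dual of \cite[Theorem~1.1.4]{RC2}. Part (3) is the functoriality of the Sen morphism \cite[Theorem~1.0.4]{RC1}, applied to the morphism from the Galois cover $\tW\to W$ to the Galois cover $\tX\to X_U$.
\end{proof}

We can now carry out step (a).

\begin{prop}\label{prop:zariski}
Let $\tY$ be a connected component of $\tX$, and $\Omega\subseteq\Fl$ a non-empty Zariski open set. Then $\tY\cap\pi^{-1}(\Omega^\an)$ is non-empty and connected.
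\end{prop}

\begin{proof}
Embed $\Fl$ in the space of lines in $\bigwedge^d\fg_C$ by $z\mapsto\bigwedge^d\fn_z$. Suppose first that $\Omega$ is the non-vanishing locus of a homogeneous polynomial $F$ of degree $r$. The space $\tY$ is a connected Galois cover of a component $Y$ of $X_U$; call its group $\Gamma$. By Theorem~\ref{thm:known}(2),
\[
f=F\bigl(\textstyle\bigwedge^d\theta\bigr)\in H^0\bigl(\tY,(\det T_Y)^{-r}\otimes\hO\bigr)
\]
has non-vanishing locus $\tY\cap\pi^{-1}(\Omega^\an)$.

Let $x\in\tY$, and let $L$ be its completed residue field, so that $\pi(x)$ comes from an $L$-point of $\Fl$. As $G^\ad$ acts transitively on $\Fl$, the condition $g\pi(x)\notin\Omega$ defines a proper closed subvariety of $G^\ad_L$. Expanding an equation for it in a $\bQ_p$-basis of $L$, we see that the elements of $G^\ad(\bQ_p)$ satisfying the condition lie on a hypersurface defined over $\bQ_p$. They therefore form a set of Haar measure zero. By \eqref{eq:strong}, the image of $\Gamma$ in $G^\ad(\bQ_p)$ is open. Hence $\{\gamma\in\Gamma:f(\gamma x)=0\}$ has measure zero, and Theorem~\ref{thm:zeros} applies.

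A general $\Omega$ is a union of non-empty open sets of this special form. The intersection of two of them is again of this form, so its preimage meets $\tY$. The result follows.
\end{proof}

\section{Neighbourhoods of the ordinary locus}\label{s:finite}

In this section we carry out step (b). Fix an ordinary point $z$.

\subsection{A contracting element}

The Galois conjugates of $Q_z$ all contain a common parabolic subgroup. Their intersection is therefore a parabolic subgroup $P$ defined over $\bQ_p$, and $P(\bQ_p)$ is the stabiliser of $z$ in $G(\bQ_p)$. The Lie algebra of the unipotent radical $N$ of $P$ satisfies
\begin{equation}\label{eq:nilradical}
\fn_P\otimes\overline{\bQ}_p=\sum_{\sigma\in\operatorname{Gal}(\overline{\bQ}_p/\bQ_p)}\sigma(\fn_z).
\end{equation}
Choose a cocharacter $\lambda$ of $G^{\mathrm{sc}}_{\bQ_p}$ whose non-negative weight spaces make up $\operatorname{Lie}P$. Let $M\subseteq G$ be its centraliser, so that $P=MN$, and let $\overline N$ be the opposite unipotent radical. Let $t\in G^+$ be the image of $\lambda(p^{-1})$.

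Let $V\subseteq\bigwedge^d\fg_C$ be the subrepresentation generated by the line $\bigwedge^d\fn_z$, so that $\Fl$ embeds in the space of lines in $V$. This line is stable under $P$, so it generates $V$ under $\operatorname{Lie}\overline N$. It is therefore the whole of the highest $\lambda$-weight space of $V$. Choose a basis of $\lambda$-eigenvectors of $V$ whose first member spans this line, and let $w_0,\dots,w_r$ be the corresponding coordinates. For $i\geq1$, the element $t$ multiplies $w_i/w_0$ by a positive power of $p$. Put
\[
\Omega=\{w_0\neq0\}\subseteq\Fl,\qquad B=\{|w_i|<|w_0|\text{ for all }i\geq1\}\subseteq\Fl^\an,\qquad B_k=t^kB .
\]
The $B_k$ are open and form a basis of neighbourhoods of $z$. The closure of $B_{k+1}$ is contained in $B_k$, and $\bigcup_{k\in\bZ}B_k=\Omega^\an$.

For a compact open subgroup $U$, write $N_U$, $M_U$, $\overline N_U$ for its intersections with $N(\bQ_p)$, $M(\bQ_p)$, $\overline N(\bQ_p)$. We call $U$ \emph{small} if $U\subseteq U_0$, $UB=B$, and
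\begin{equation}\label{eq:iwahori}
U=\overline N_UM_UN_U,\qquad t\overline N_Ut^{-1}\subseteq\overline N_U,\qquad t^{-1}N_Ut\subseteq N_U .
\end{equation}
Small subgroups form a basis of neighbourhoods of the identity: take $\exp(p^n\Lambda)$ for a $\lambda$-graded lattice $\Lambda\subseteq\operatorname{Lie}G_{\bQ_p}$ and large $n$. For small $U$ we have $U\cap P(\bQ_p)=M_UN_U$, and so
\begin{equation}\label{eq:parabolic}
t^{-k}\bigl(U\cap P(\bQ_p)\bigr)t^k\subseteq U\qquad\text{for all }k\geq0 .
\end{equation}

Fix a small $U$. For $k\geq0$, let $W_k^\tor\subseteq X_U^\tor$ be the image of $(\pi^\tor)^{-1}(B_k)$, and let $W_k=W_k^\tor\cap X_U$. These sets are open, and $\pi_0(W_k)=\pi_0(W_k^\tor)$. For a component $W$ of $W_k$, we write $W^\tor$ for the corresponding component of $W_k^\tor$. The closure of $W_{k+1}^\tor$ is contained in $W_k^\tor$. So
\[
O_U=\bigcap_{k\geq0}W_k^\tor
\]
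is compact, and the $W_k^\tor$ form a basis of its neighbourhoods. By compactness, $O_U$ is the image of $\Ig_z$ in $X_U^\tor$.

\subsection{Finiteness of the set of components}

For $k\geq0$ put $U_k=U\cap t^{-k}Ut^k$. Let
\[
\alpha_k,\beta_k\colon X_{U_k}\to X_U
\]
be the finite \'etale maps induced by $x\mapsto x$ and $x\mapsto t^kx$ on $\tX$.

\begin{lem}\label{lem:monodromy}
Let $W$ be a component of $W_0$ such that $W^\tor$ meets $O_U$. Then the number of components of $\alpha_k^{-1}(W)$ is bounded independently of $k$.
\end{lem}

\begin{proof}
Choose $x\in\Ig_z$ above $W^\tor$. At each finite level, take the component of the preimage of $W^\tor$ containing the image of $x$, and remove its boundary. The inverse limit of these connected spaces is a component $\tW$ of the preimage of $W$ in $\tX$, and $x$ lies in its closure. Let $\Gamma$ and $\fh$ be attached to $\tW$ as in Theorem~\ref{thm:known}(3).

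By parts (2) and (3) of that theorem, $\pi(\tW)$ is contained in the closed subvariety of $\Fl$ consisting of those $z'$ for which $\fn_{z'}$ lies in $\fh$ after extension of scalars. By continuity, so is $z=\pi^\tor(x)$. Since $\fh$ is defined over $\bQ_p$, \eqref{eq:nilradical} now gives $\fn_P\subseteq\fh$. So the image of $\Gamma$ in $G^\ad(\bQ_p)$ contains an open subgroup of $N(\bQ_p)$. In other words, there is an open subgroup $N_1\subseteq N_U$ such that $N_1\subseteq\Gamma Z_U$, where $Z_U$ is the intersection of $U$ with the centre of $G$.

The components of $\alpha_k^{-1}(W)$ are in bijection with $U_k\backslash U/\Gamma$. By \eqref{eq:iwahori}, the group $U_k$ contains $\overline N_UM_U$. Hence it contains $Z_U$, and $U=U_kN_U$. The number of double cosets is thus at most $[N_U:N_1]$.
\end{proof}

\begin{prop}\label{prop:finite}
There are only finitely many locally constant functions $O_U\to\bF_2$.
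\end{prop}

\begin{proof}
Let $W'$ be the union of the components $W$ of $W_0$ for which $W^\tor$ meets $O_U$. As $O_U$ is compact, there are finitely many of these, and $W_j\subseteq W'$ for some $j$. By Lemma~\ref{lem:monodromy} there is an integer $c$ such that $\alpha_k^{-1}(W')$ has at most $c$ components for every $k$.

Since $UB=B$, the preimage of $W'$ in $\tX$ is contained in $\pi^{-1}(B)$. It contains $\pi^{-1}(B_j)$. Applying $t^k$, we find that
\[
W_{k+j}\subseteq\beta_k\bigl(\alpha_k^{-1}(W')\bigr)\subseteq W_k .
\]
So $W_{k+j}$ meets at most $c$ components of $W_k$. A component of $W_k^\tor$ which meets $O_U$ meets the open set $W_{k+j}^\tor$, and hence meets $W_{k+j}$. Thus $O_U$ meets at most $c$ components of $W_k^\tor$, for every $k$.

Any finite partition of $O_U$ into non-empty open and closed subsets extends to a partition of some $W_k^\tor$ into open subsets. It therefore has at most $c$ parts, which proves the proposition.
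\end{proof}

\section{Connectedness of the ordinary Igusa tower}\label{s:main}

It remains to combine the two steps. We keep the notation of \S\ref{s:finite}, and first work at finite level.

\begin{prop}\label{prop:finite_level}
Let $U$ be small and let $Y^\tor$ be a component of $X_U^\tor$. Then $O_U\cap Y^\tor$ is non-empty and connected.
\end{prop}

\begin{proof}
Let $Y=Y^\tor\cap X_U$, and choose a component $\tY$ of $\tX$ above $Y$. By Proposition~\ref{prop:zariski}, $\tY$ meets $\pi^{-1}(\Omega^\an)$. Since $t$ preserves $\tY$ by \eqref{eq:strong}, it follows that $\tY$ meets every $\pi^{-1}(B_k)$. So $O_U\cap Y^\tor$ is non-empty by compactness.

Let $E$ be the set of locally constant functions $O_U\to\bF_2$, which is finite by Proposition~\ref{prop:finite}. The $W_k^\tor$ form a basis of neighbourhoods of $O_U$, and $\pi_0(W_k)=\pi_0(W_k^\tor)$, so
\[
E=\varinjlim_kH^0(W_k^\tor,\bF_2)=\varinjlim_kH^0(W_k,\bF_2).
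\]
We use the last description to make $t^{-1}$ act on $E$. By \eqref{eq:parabolic}, the open subgroup $U\cap tUt^{-1}$ contains the stabiliser of $z$ in $U$. Its complement in $U$ is compact. So for all large $k$, every $u\in U$ with $uB_k\cap B_k\neq\emptyset$ lies in $tUt^{-1}$. For such $k$, the homeomorphism $t^{-1}\colon\pi^{-1}(B_k)\to\pi^{-1}(B_{k-1})$ descends to a continuous surjection
\[
\Phi\colon W_k\to W_{k-1}.
\]
These maps are compatible as $k$ varies, so they induce a map $\Phi^*\colon E\to E$. It is injective because each $\Phi$ is surjective. As $E$ is finite, $(\Phi^*)^m$ is the identity for some $m\geq1$.

Now let $e\in E$. Represent it by a function on $W_k$, and let $\tilde e$ be the pullback of this function to $\pi^{-1}(B_k)$. Since $(\Phi^*)^me=e$, after increasing $k$ we have
\[
\tilde e(t^mx)=\tilde e(x)\qquad\text{for all }x\in\pi^{-1}(B_k).
\]
Hence $\tilde e$ extends to a locally constant function on
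\[
\pi^{-1}(\Omega^\an)=\bigcup_{n\geq0}t^{-mn}\pi^{-1}(B_k),
\]
by the rule $\tilde e(x)=\tilde e(t^{mn}x)$ for $n\gg0$. By Proposition~\ref{prop:zariski}, this function is constant on $\tY\cap\pi^{-1}(\Omega^\an)$.

We claim that $\tY\cap\pi^{-1}(B_k)$ surjects onto $Y\cap W_k$. Let $x\in\pi^{-1}(B_k)$ lie above $Y$, and choose $u\in U$ with $ux\in\tY$. Write $u=\bar nq$ with $\bar n\in\overline N_U$ and $q\in U\cap P(\bQ_p)$. As $\bar n\in G^+$, we have $qx\in\tY$ by \eqref{eq:strong}. Moreover $qB_k=t^k(t^{-k}qt^k)B=B_k$ by \eqref{eq:parabolic}. So $qx\in\tY\cap\pi^{-1}(B_k)$, which proves the claim.

It follows that $e$ is constant on $Y\cap W_k$, and hence on $Y^\tor\cap O_U$. This holds for every $e\in E$, and $Y^\tor\cap O_U$ is open and closed in $O_U$. So it is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tY^\tor$ be a component of $\tX^\tor$, with image $Y_U^\tor$ at level $U$. The preimage of $O_U$ in $\tX^\tor$ is $(\pi^\tor)^{-1}(Uz)$, and the intersection of the sets $Uz$ over all small $U$ is $\{z\}$. Therefore
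\[
\Ig_z\cap\tY^\tor=\varprojlim_{U\text{ small}}\bigl(O_U\cap Y_U^\tor\bigr).
\]
By Proposition~\ref{prop:finite_level}, this is a cofiltered limit of non-empty connected compact Hausdorff spaces. So it is non-empty and connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ordinary}]
The minimal parabolic $\bQ_p$-subgroups of $G$ are conjugate under $G(\bQ_p)$, and each is contained in at most one member of $\Fl$. So the ordinary points form a single orbit $G(\bQ_p)z$, which is homeomorphic to the profinite set $G(\bQ_p)/P(\bQ_p)$. By Theorem~\ref{thm:main}, the continuous $U$-equivariant map
\[
(\pi^\tor)^{-1}\bigl(G(\bQ_p)z\bigr)\to G(\bQ_p)/P(\bQ_p)\times\pi_0(\tX)
\]
is surjective with connected fibres. This remains true after dividing by $U$. The source then becomes $X_U^\ord$ and the target is still profinite, so the fibres are exactly the components of $X_U^\ord$.

If $U$ is hyperspecial, it acts transitively on $G(\bQ_p)/P(\bQ_p)$, and so the set of components is $(U\cap P(\bQ_p))\backslash\pi_0(\tX)$. In this case $U$ is generated by $U\cap P(\bQ_p)$ and unipotent elements, and the latter act trivially on $\pi_0(\tX)$ by \eqref{eq:strong}. The set of components is therefore $U\backslash\pi_0(\tX)=\pi_0(X_U^\tor)$.
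\end{proof}

\begin{thebibliography}{ABBR15}

\bibitem[ABBR15]{ABBR}
O.~Amini, M.~Baker, E.~Brugall\'e and J.~Rabinoff.
Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta.
\emph{Res. Math. Sci.} 2, 2015.

\bibitem[Ahl73]{Ahlfors}
L.V.~Ahlfors.
\emph{Conformal Invariants}.
McGraw-Hill, 1973.

\bibitem[Ber90]{Ber}
V.~Berkovich.
\emph{Spectral Theory and Analytic Geometry over Non-Archimedean Fields}.
Math. Surveys and Monographs 33, AMS, 1990.

\bibitem[BP]{BP}
G.~Boxer and V.~Pilloni.
Higher Coleman theory.
arXiv:2110.10251.

\bibitem[BST]{BST}
B.~Bakker, A.~Shankar and J.~Tsimerman.
Integral canonical models of exceptional Shimura varieties.
Preprint.

\bibitem[CO11]{CO}
C.-L.~Chai and F.~Oort.
Monodromy and irreducibility of leaves.
\emph{Ann. of Math.} 173:1359--1396, 2011.

\bibitem[CS17]{CS}
A.~Caraiani and P.~Scholze.
On the generic part of the cohomology of compact unitary Shimura varieties.
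\emph{Ann. of Math.} 186:649--766, 2017.

\bibitem[CTT16]{CTT}
A.~Cohen, M.~Temkin and D.~Trushin.
Morphisms of Berkovich curves and the different function.
\emph{Adv. Math.} 303:800--858, 2016.

\bibitem[Del79]{Deligne}
P.~Deligne.
Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques.
\emph{Proc. Sympos. Pure Math.} 33(2):247--289, 1979.

\bibitem[DLLZ23]{DLLZ}
H.~Diao, K.-W.~Lan, R.~Liu and X.~Zhu.
Logarithmic Riemann--Hilbert correspondences for rigid varieties.
\emph{J. Amer. Math. Soc.} 36:483--562, 2023.

\bibitem[FC90]{FC}
G.~Faltings and C.-L.~Chai.
\emph{Degeneration of Abelian Varieties}.
Springer, 1990.

\bibitem[Hid04]{Hida1}
H.~Hida.
\emph{$p$-adic Automorphic Forms on Shimura Varieties}.
Springer, 2004.

\bibitem[Hid11]{Hida2}
H.~Hida.
Irreducibility of the Igusa tower over unitary Shimura varieties.
\emph{Clay Math. Proc.} 13, 2011.

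\bibitem[Igu68]{Igusa}
J.~Igusa.
On the algebraic theory of elliptic modular functions.
\emph{J. Math. Soc. Japan} 20:96--106, 1968.

\bibitem[KS]{KS}
A.~Kret and S.W.~Shin.
$H^0$ of Igusa varieties via automorphic forms.
arXiv:2102.10690.

\bibitem[MY]{MY}
K.~Madapusi and A.~Youcis.
On canonicity for integral models of Shimura varieties with hyperspecial level.
arXiv:2604.06442.

\bibitem[Pan22]{Pan}
L.~Pan.
On locally analytic vectors of the completed cohomology of modular curves.
\emph{Forum Math. Pi} 10:e7, 2022.

\bibitem[RCa]{RC1}
J.E.~Rodr\'iguez Camargo.
Geometric Sen theory over rigid analytic spaces.
arXiv:2205.02016.

\bibitem[RCb]{RC2}
J.E.~Rodr\'iguez Camargo.
Locally analytic completed cohomology.
arXiv:2209.01057.

\bibitem[Rib75]{Ribet}
K.~Ribet.
$p$-adic interpolation via Hilbert modular forms.
\emph{Proc. Sympos. Pure Math.} 29:581--592, 1975.

\bibitem[Sch13]{Sch13}
P.~Scholze.
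$p$-adic Hodge theory for rigid-analytic varieties.
\emph{Forum Math. Pi} 1:e1, 2013.

\bibitem[Sch15]{Sch15}
P.~Scholze.
On torsion in the cohomology of locally symmetric varieties.
\emph{Ann. of Math.} 182:945--1066, 2015.

\bibitem[vHX]{vHX}
P.~van Hoften and L.X.~Xiao.
Monodromy and irreducibility of Igusa varieties.
arXiv:2102.09870.

\end{thebibliography}

\end{document}
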